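\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Cap}{cap}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\cl}{cl}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\title{On the Degrees at which Reed-Muller Codes Achieve Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the binary Reed-Muller code $\RM(m,r)$ achieves capacity for random erasures at every degree $1\le r\le m-2$. We also prove that it achieves capacity for random errors, and on every binary memoryless symmetric channel, at every degree $1\le r\le m/2+o(m/\log m)$. Both results concern the block error probability. The gap to capacity is measured multiplicatively, so they remain meaningful when the rate tends to $0$ or to $1$. In the low-rate regime, Sberlo and Shpilka had reached degree $m/50$ for erasures and $m/70$ for errors.

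For errors the statement cannot hold at all degrees, as it fails for $r=m-3$. For $r=\gamma m$ with $1/2<\gamma<1$ we do not decide it, but we show that the code corrects the optimal number of random errors up to a factor $\mathrm{poly}(m)$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

The Reed-Muller (RM) code $\RM(m,r)$ consists of the evaluation vectors of polynomials of degree at most $r$ on $\F_2^m$. Its length is $N=2^m$, its dimension is $D(m,r)=\binom{m}{\le r}$, and its rate is $R=R(m,r)=D(m,r)/N$. We ask for which degrees it tolerates as much random noise as Shannon's bound allows.

The rate stays away from $0$ and $1$ only when $r=m/2\pm O(\sqrt m)$. In this window the answer is known. Kudekar et al.\ \cite{KKM17} proved that RM codes achieve capacity for the binary erasure channel (BEC). For the binary symmetric channel (BSC), and for all binary memoryless symmetric (BMS) channels, Reeves and Pfister \cite{RP24} showed that the bit error vanishes below capacity, and Abbe and Sandon \cite{AS23a} showed the same for the block error. See also \cite{AS23b,PR25}.

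At all other degrees an additive gap to capacity carries no information. Following Abbe, Shpilka and Wigderson \cite{ASW15}, we measure the gap relative to the rate or to the redundancy.

\begin{defn}\label{def:capacity}
The family $\RM(m,r(m))$ achieves capacity for a class of channels if the following holds. For every fixed $\eps\in(0,1)$, and all channels $W=W_m$ in the class with
\begin{equation}\label{eq:gap}
\Cap(W)\ \ge\ R+\eps\min\{R,1-R\},
\end{equation}
the block error probability of maximum likelihood decoding tends to $0$ as $m\to\infty$.
\end{defn}

For erasures this amounts to two questions on interpolation. Do $(1+\eps)D(m,r)$ random points determine a polynomial of degree $r$? Do $(1-\eps)D(m,r)$ random points impose independent conditions on it?

Abbe, Shpilka and Wigderson proved capacity for $r=o(m)$ on the BEC and the BSC, and for $r$ very close to $m$ on the BEC. Sberlo and Shpilka \cite{SS20} reached $r\le m/50$ on the BEC and $r\le m/70$ on the BSC through new bounds on the weight distribution, and asked whether the missing degrees can be filled in. Bhandari, Harsha, Saptharishi and Srinivasan \cite{BHSS22} settled $r\ge(1-\gamma_0)m$ on the BEC, for a small absolute constant $\gamma_0$. Luh \cite{Luh26} recently obtained finer results on independent conditions for fixed degree. To our knowledge, capacity was open on both channels for most constant values of $r/m$.

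\subsection{Our results}

Our first result closes the problem for erasures.

\begin{thm}\label{thm:bec}
For any degrees $1\le r(m)\le m-2$, the family $\RM(m,r)$ achieves capacity for the BEC.
\end{thm}

The range is best possible, since the repetition code ($r=0$) and the parity code ($r=m-1$) fail with constant probability. Our second result covers all BMS channels at every rate that does not tend to $1$, and somewhat beyond.

\begin{thm}\label{thm:bms}
For any degrees $1\le r(m)\le m/2+o(m/\log m)$, the family $\RM(m,r)$ achieves capacity for BMS channels, and in particular for the BSC.
\end{thm}

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
 & Low rate & Constant rate & High rate & This work\\ \hline
BEC & $r\le m/50$ \cite{SS20} & \cite{KKM17} & $r\ge(1-\gamma_0)m$ \cite{BHSS22} & $1\le r\le m-2$\\ \hline
BSC & $r\le m/70$ \cite{SS20} & \cite{RP24,AS23a} & ? & $1\le r\le \frac m2+o(\frac{m}{\log m})$\\ \hline
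\end{tabular}
\caption{Degrees at which RM codes achieve capacity.}
\end{table}

Some upper limit on the degree is needed in Theorem~\ref{thm:bms}, as a simple example shows.

\begin{prop}\label{prop:counter}
The family $\RM(m,m-3)$ does not achieve capacity for the BSC.
\end{prop}

For linear degrees above $m/2$ we fall short of capacity for errors, but only by a factor polylogarithmic in the length.

\begin{thm}\label{thm:high}
For every $\gamma\in(1/2,1)$ there is a constant $a$ such that $\RM(m,\lceil\gamma m\rceil)$ has vanishing block error on every BMS channel with $1-\Cap(W)\le m^{-a}(1-R)$. In particular, it corrects $(1-R)N/\mathrm{poly}(m)$ random errors.
\end{thm}

Earlier results for errors at such rates were derived from results for erasures \cite{ASW15,SSV17,BHSS22}, and lose a factor exponential in $m$. The derivation in \cite{SSV17} is algorithmic: if $\RM(m,m-s-1)$ can correct erasures on a set, then $\RM(m,m-2s-2)$ can correct errors on that set in time $\mathrm{poly}(N)$. Theorem~\ref{thm:bec} therefore gives the following.

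\begin{cor}
Fix $\eps>0$. For all $1\le s\le m/2-1$, the code $\RM(m,m-2s-2)$ can be decoded in time $\mathrm{poly}(N)$, with high probability, from random errors of probability $p\le(1-\eps)R(m,s)$.
\end{cor}

\subsection{Proof strategy}

The proof in \cite{SS20} is a union bound over all codewords. We use such a bound only for codewords of very small weight. The rest of the argument has three parts.

\paragraph{Degrees near $m/2$.} We estimate a bit from each affine subspace of codimension $j$ through it, and combine the estimates. This scheme comes from \cite{RP24,AS23a,AS23b}. We analyze it with Finner's inequality \cite{Fin92}, as in the tail bound for read-$k$ families \cite{GLSS15}. The error then decays doubly exponentially in $j$. However, each unit of codimension changes the rate by a factor $2(1-r/m)$, so this suffices only when $r/m\to1/2$.

\paragraph{Low rates.} Let $r/m\to\gamma<1/2$. A subspace of codimension $k$ contains a fraction $2^{-k}$ of the points, but it carries a much larger fraction $(1-\gamma)^k$ of the dimension. So a union of such subspaces can almost determine the codeword while covering almost no points. We show that channel outputs of total capacity $\kappa$ are at least as informative as the exact values on a subspace that carries $\kappa$ new dimensions. We then exchange channel outputs for subspaces, one at a time. The exchange is similar in spirit to the specialization of points to a hyperplane in \cite{AH95}. It shows that the conditional entropy of the codeword is negligible.

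\paragraph{Erasures at high rates.} The previous step shows that random points impose almost independent conditions. To obtain exact independence, we consider the polynomials that vanish on a subspace of codimension $k$, and let $k$ grow. At each step, Wei's bound on generalized Hamming weights \cite{Wei91} raises the probability of a dependency to a power larger than one.

\subsection{Organization}

Section~\ref{sec:prelim} collects notation and known tools. Sections~\ref{sec:subspaces} and~\ref{sec:entropy} carry out the first two steps above. Section~\ref{sec:errors} proves the results on errors, and Section~\ref{sec:erasures} proves Theorem~\ref{thm:bec}. Section~\ref{sec:discussion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Logarithms and entropies are in base $2$, and $h$ is the binary entropy function. To prove that a quantity tends to $0$, we freely pass to subsequences of $m$.

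\subsection{Reed-Muller codes}

We write $K=D(m,r)$ and
\[
\tau=\tau(m,r)=\min\{\sqrt m,\ 1/|1-2r/m|\}.
\]
A \emph{flat} is an affine subspace. We use the following standard facts. The code $\RM(m,r)$ is invariant under affine bijections, and its dual is $\RM(m,m-r-1)$. Its nonzero words have relative weight $\wt(f)\ge2^{-r}$. The Hamming ball of radius $r$ is an information set. The restriction of the code to a flat of codimension $j$ is $\RM(m-j,r)$, and the indicator of that flat has degree $j$.

For $Z\subseteq\F_2^n$, let $\rk_d(Z)$ be the dimension of the restriction of $\RM(n,d)$ to $Z$. A random translate of an information set meets $Z$ in at most $\rk_d(Z)$ points. Hence
\begin{equation}\label{eq:linear}
|Z|/2^n\le \rk_d(Z)/D(n,d).
\end{equation}

\begin{thm}[\cite{Wei91}; see also \cite{KS05,BHL12}]\label{thm:wei}
If $0\le\ell\le n$ is an integer and $|Z|\ge2^{n-\ell}$, then $\rk_d(Z)\ge D(n-\ell,d)$.
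\end{thm}

\begin{thm}[\cite{SS20}]\label{thm:weights}
Let $\gamma=r/m\le1/2$. The number of $f\in\RM(m,r)$ with $\wt(f)\le2^{-\ell}$ is at most $2^{O(m^4)+17(2\ell+6)\gamma^{\ell-1}K}$.
\end{thm}

For the two extreme ranges of degrees we rely on earlier work.

\begin{thm}[\cite{ASW15,BHSS22}]\label{thm:extreme}
(a) If $1\le r=o(m)$, then $\RM(m,r)$ achieves capacity for the BSC.
(b) There is an absolute constant $\gamma_0>0$ such that $\RM(m,m-s-1)$ achieves capacity for the BEC whenever $1\le s\le\gamma_0m$.
\end{thm}

\subsection{Shannon's noise model}

Every BMS channel $W$ is equivalent to one of the following form. It draws $\theta\in[0,1]$ from a fixed distribution, and then a bit $z$ with $\Pr[z=1]=(1-\theta)/2$. On input $a$ it outputs $(\theta,a+z)$. We call $(\theta,z)$ the \emph{noise}. For the BSC $\theta$ is constant, and for the BEC $\theta\in\{0,1\}$. The capacity is $\Cap(W)=\E\,\psi(\theta)$, where
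\[
\psi(\theta)=1-h\Big(\frac{1-\theta}2\Big)=\frac1{2\ln2}\sum_{k\ge1}\frac{\theta^{2k}}{k(2k-1)},
\qquad \frac{\theta^2}{2\ln 2}\le\psi(\theta)\le\theta^2 .
\]
When a word $f$ is sent, $Y$ denotes the output and $Y_{\sim x}$ the output with coordinate $x$ omitted. Maximum likelihood (ML) decoding breaks ties uniformly. For a linear code, or a coset of one, its error probability is then the same for every transmitted word.

For a random bit $X$, put $\var(X)=1-(\E(-1)^X)^2$. Let $\var(X\mid Y)$ be the expectation of this quantity under the conditional law given $Y$. Further conditioning cannot increase it. It is at most $H(X\mid Y)$, and it is at least the error probability of the best estimate of $X$ from $Y$.

\subsection{Useful inequalities}

\begin{lem}\label{lem:info}
For every random bit $X$ and BMS channel $W$, we have $I(X;W(X))\ge\Cap(W)\var(X)$. If $W$ is a BSC with $\theta<1$, then also $I(X;W(X))\le\Cap(W)\var(X)/(1-\theta^2)$.
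\end{lem}
\begin{proof}
With $b=\E(-1)^X$, the information equals $\E[\psi(\theta)-\psi(b\theta)]$. Apply $1-b^2\le1-b^{2k}\le k(1-b^2)$ to each term of the series.
\end{proof}

\begin{lem}\label{lem:finner}
Fix $x\in\F_2^m$ and $1\le j<m$, and let $(Z_y)_{y\ne x}$ be independent random variables. For each of the $M$ flats $F\ni x$ of codimension $j$, let $\phi_F\ge0$ be a function of $(Z_y)_{y\in F\setminus\{x\}}$. Then
\[
\E\prod_F\phi_F^{2^j/M}\le\Big(\frac1M\sum_F\E\,\phi_F\Big)^{2^j}.
\]
\end{lem}
\begin{proof}
Finner's inequality \cite{Fin92} states that $\E\prod\phi_F^{c_F}\le\prod(\E\phi_F)^{c_F}$, provided that for each variable the exponents of the functions reading it sum to at most $1$. Each $y\ne x$ lies in at most $2^{-j}M$ of the flats, so we may take $c_F=2^j/M$. Finish with the AM-GM inequality.
\end{proof}

The following estimates are proved in Appendix~\ref{app:comb}.

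\begin{lem}\label{lem:comb}
\begin{enumerate}
\item[(a)] If $\tau$ exceeds an absolute constant and $0\le j\le\tau$, then $R(m-j,r)\le R+O(j/\tau)\min\{R,1-R\}$.
\item[(b)] Suppose that $\gamma=r/m$ is bounded away from $0$, and that $1-2\gamma\ge1/\log^2m$. Then, uniformly for $0\le a,b\le\log^{10}m$,
\[
D(m-a-b,r-b)=(1+o(1))\,(1-\gamma)^a\gamma^bK.
\]
\item[(c)] If $0<\delta\le1/4$ and $d\le(1/2-\delta)n$, then every $Z\subseteq\F_2^n$ satisfies
\[
|Z|/2^n\le2\big(\rk_d(Z)/D(n,d)\big)^{1+\delta^2}.
\]
\end{enumerate}
\end{lem}

\section{Decoding from subspaces}\label{sec:subspaces}

Fix a BMS channel $W$, and let $f$ be uniform in $\RM(m,r)$. Put $v(m,r)=\var(f(x)\mid Y_{\sim x})$, and let $\err(m,r)$ be the error probability of the best estimate of $f(x)$ from $Y_{\sim x}$. Neither depends on $x$. We start with a weak bound of the usual area-theorem type \cite{KKM17,AS23a}, in a form that is useful at both extremes of the rate.

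\begin{lem}\label{lem:weak}
With $c=\Cap(W)$, we have $v(m,r)\le\min\{R/c,\ (1-c)/(1-R)\}$.
\end{lem}
\begin{proof}
By the chain rule and Lemma~\ref{lem:info},
\[
K\ge I(f;Y)=\sum_xI(f(x);Y_x\mid Y_{<x})\ge Nc\,v(m,r).
\]
For the second bound, write $Y=(\boldsymbol\theta,y)$ with $y=f+z$. Then $H(y\mid\boldsymbol\theta)\le K+N(1-c)$. Expand the left side by the chain rule, starting with an information set. Its coordinates contribute $K$. Each other coordinate $x$ contributes at least
\[
H(y_x\mid y_{\sim x},\boldsymbol\theta,z_x)=H(f(x)\mid Y_{\sim x})\ge v(m,r).
\]
Thus $(N-K)v(m,r)\le N(1-c)$.
\end{proof}

\begin{lem}\label{lem:boost}
For $1\le j<m$, we have $\err(m,r)\le v(m-j,r)^{2^{j-1}}$.
\end{lem}
\begin{proof}
For a flat $F\ni x$ of codimension $j$, put
\[
\pi_F(a)=\Pr[f(x)=a\mid Y_{F\setminus\{x\}}],\qquad \phi_F=\sqrt{\pi_F(1+f(x))/\pi_F(f(x))}.
\]
Since the code is linear and the channel is symmetric, $\phi_F$ depends only on the noise on $F\setminus\{x\}$. As $f|_F$ is uniform in $\RM(m-j,r)$,
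\[
\E\,\phi_F\le\E\,2\sqrt{\pi_F(0)\pi_F(1)}\le\sqrt{v(m-j,r)}.
\]
Estimate $f(x)$ by the value $a$ that maximizes $\prod_F\pi_F(a)$. An error implies $\prod_F\phi_F\ge1$. Now apply Markov's inequality and Lemma~\ref{lem:finner}.
\end{proof}

\begin{prop}\label{prop:bit}
There is an absolute constant $c_0>0$ such that, if \eqref{eq:gap} holds and $c_0\eps\tau\ge1$, then
\[
\err(m,r)\le\exp\big(-\eps\,2^{c_0\eps\tau}/16\big).
\]
\end{prop}
\begin{proof}
Let $j=\lfloor c_0\eps\tau\rfloor$. For small $c_0$, Lemma~\ref{lem:comb}(a) gives $R(m-j,r)\le R+\frac\eps2\min\{R,1-R\}$. Lemma~\ref{lem:weak} then gives $v(m-j,r)\le1-\eps/4$; use its first bound if $R\le1/2$ and its second bound otherwise. Apply Lemma~\ref{lem:boost}.
\end{proof}

A union bound over the $2^m$ coordinates gives the next corollary. It includes the constant-rate theorem of \cite{AS23a}.

\begin{cor}\label{cor:middle}
If $\tau/\log m\to\infty$, then $\RM(m,r)$ achieves capacity for BMS channels.
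\end{cor}

\section{Conditional entropy at low rates}\label{sec:entropy}

\subsection{Bounding entropy by variance}

The next two lemmas hold for arbitrary distributions on a coset of an RM code. The monotonicity argument in the first one is related to the ordering of conditional entropies in \cite{AY20}.

\begin{lem}\label{lem:restrict}
Let $f$ be a random element of a coset of $\RM(m,r)$. Let $r\le t\le m$, and let $F$ be a uniformly random flat of dimension $t$. Then
\[
\frac{H(f)}{D(m,r)}\le\frac{\E_F\,H(f|_F)}{D(t,r)}.
\]
\end{lem}
\begin{proof}
Put $\rho(A)=\E_\sigma H(f|_{\sigma A})$, where $\sigma$ is a uniform affine bijection, and put $\rho(x\mid A)=\rho(A\cup\{x\})-\rho(A)$. This quantity is affine invariant and nonincreasing in $A$. View $\F_2^t$ as a coordinate subspace of $\F_2^m$.

Let $n\in\{t,m\}$. Give the points of $\F_2^n$ independent uniform labels in $[0,1]$, and order them by Hamming weight and then by label. Suppose $x$ has weight $d$ and label $u$. Then its set $P$ of predecessors contains all points of smaller weight, and contains each other point of weight $d$ independently with probability $u$. Let $\lambda_n(d)=\E\,\rho(x\mid P)$. Since the ball of radius $r$ is an information set, the chain rule gives
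\[
H(f)=\sum_{d\le r}\binom md\lambda_m(d),\qquad \E_FH(f|_F)=\sum_{d\le r}\binom td\lambda_t(d).
\]
Clearly $\lambda_m(d)\le\lambda_t(d)$.

We claim that $\lambda_t(d+1)\le\lambda_t(d)$. Let $x$ have weight $d+1$ and $x_i=1$, and translate by the unit vector $e_i$. The point $x+e_i$ has weight $d$. The set $P+e_i$ contains every point of weight less than $d$, and every point of weight $d$ whose $i$th coordinate is $1$. It contains each remaining point of weight $d$, other than $x+e_i$, independently with probability $u$. So it stochastically dominates the predecessor set of $x+e_i$ at label $u$, which proves the claim.

Finally, $\binom md/\binom td$ is nondecreasing in $d$. Hence the average of the nonincreasing sequence $\lambda_t(d)$ with weights $\binom md$ is at most its average with weights $\binom td$.
\end{proof}

\begin{lem}\label{lem:variance}
Let $r/m\to\gamma\in(0,1/2)$. Every random element $f$ of a coset of $\RM(m,r)$ satisfies
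\[
H(f)\le D(m,r)\big(\E_x\var(f(x))+o(1)\big),
\]
where the $o(1)$ term does not depend on the law of $f$.
\end{lem}
\begin{proof}
Fix a small $\delta>0$. By the central limit theorem we can choose $t=2r+O(\sqrt r)$ with $R(t,r)\to\delta$. For large $m$ we have $t\le m$.

Let $F$ be a flat of dimension $t$, and send $f|_F$ through the BSC of capacity $(1+\delta)R(t,r)$. This channel has $\theta^2=O(\delta)$. Since $\tau(t,r)=\Omega(\sqrt t)$, Corollary~\ref{cor:middle} shows that ML decoding has error probability $o(1)$ on each word of the coset. By Fano's inequality, $H(f|_F\mid Y)=o(D(t,r))$, whatever the law of $f$. Lemma~\ref{lem:info} now gives
\[
H(f|_F)\le\sum_{x\in F}I(f(x);Y_x)+o(D(t,r))\le D(t,r)\big(\E_{x\in F}\var(f(x))+O(\delta)+o(1)\big).
\]
Average over $F$, apply Lemma~\ref{lem:restrict}, and let $\delta\to0$.
\end{proof}

\subsection{Exchanging channel outputs for subspaces}

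Here and in Section~\ref{sec:erasures} we use the notation
\[
V_k=\{x:x_1=\dots=x_k=0\},\qquad\Omega_k=\F_2^m\setminus V_k,\qquad X_k=\{f\in\RM(m,r):f|_{V_k}=0\}.
\]
We regard $X_k$ as a code with coordinate set $\Omega_k$. Its automorphism group is transitive on $\Omega_k$, and $\dim X_k=K-D(m-k,r)$.

\begin{prop}\label{prop:entropy}
Let $r/m\to\gamma\in(0,1/2)$, and fix $k_0\ge1$ and $\eps\in(0,1)$. Let $f$ be uniform in $X_{k_0}$. If $\Cap(W)|\Omega_{k_0}|\ge(1+\eps)\dim X_{k_0}$, then $H(f\mid Y)=o(K)$.
\end{prop}
\begin{proof}
Fix a large constant $k$, and let $L=\lceil k(1-\gamma)^{-k}\rceil$. Let $U_0=\{1,\dots,k_0\}$, and choose further disjoint sets of variables $U_1,\dots,U_L$ of size $k$. Define
\[
T_i=\{x:x_{U_0}\ne0,\dots,x_{U_i}\ne0\},
\]
and let $C_i$ consist of the codewords supported on $T_i$. Thus $C_0=X_{k_0}$, and $C_i$ is spanned by the monomials of degree at most $r$ that meet each of $U_0,\dots,U_i$.

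Put $\kappa_i=\dim C_i-\dim C_{i+1}$. By Lemma~\ref{lem:comb}(b), a uniform monomial contains the variables in any bounded set asymptotically independently, each with probability $\gamma$. Hence
\begin{equation}\label{eq:dims}
\kappa_i\le\big((1-\gamma)^k+o(1)\big)K,\qquad\dim C_L\le\big(\exp(-k)+o(1)\big)K.
\end{equation}
Since $\gamma<1/2$, we have $L2^{-k}\to0$ as $k\to\infty$. Also $|T_L|\ge(1-L2^{-k})|T_0|$. So for large $k$,
\[
\Lambda:=\Cap(W)|T_L|\ge(1+\eps/2)\dim C_0.
\]

For $t\in[0,1]$, obtain $Y^t$ from $Y$ by keeping each symbol independently with probability $t$ and erasing the rest. For $f$ uniform in $C_i$, set
\[
\Phi_i(t)=H(f\mid Y^t),\qquad v_i(t)=\var(f(x)\mid Y^t)\quad(x\in T_i).
\]
The value $v_i(t)$ does not depend on $x$. Indeed, invertible linear maps on each of $U_0,\dots,U_i$, together with translations of the other variables, preserve $C_i$ and act transitively on $T_i$. Note that $v_i$ is nonincreasing.

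\paragraph{The value of channel outputs.} The entropy is multilinear in the probabilities of keeping the individual symbols. Differentiating and using Lemma~\ref{lem:info} gives
\begin{equation}\label{eq:outputs}
-\Phi_i'(t)=\sum_xI\big(f(x);Y_x\mid Y^t_{\sim x}\big)\ge\Lambda\,v_i(t).
\end{equation}

\paragraph{The value of a subspace.} We claim that
\begin{equation}\label{eq:subspace}
\Phi_i(t)-\Phi_{i+1}(t)\le\kappa_i\,v_i(t)+o(K).
\end{equation}
Let $f$ be uniform in $C_i$, and let $g$ be its restriction to $\{x_{U_{i+1}}=0\}$. Given $g$, the word $f$ is uniform in a coset of $C_{i+1}$. By symmetry of the channel, the left side of \eqref{eq:subspace} therefore equals $H(g\mid Y^t)$.

Let $U=U_0\cup\dots\cup U_{i+1}$, and write $f=\sum_{A\subseteq U}x^Af_A$. Here $f_A$ has degree at most $r-|A|$ in the variables outside $U$. Call $A$ \emph{admissible} if it meets each of $U_0,\dots,U_i$ and misses $U_{i+1}$. Knowing $g$ is the same as knowing $f_A$ for all admissible $A$. Reveal these polynomials in order of increasing $|A|$.

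The flat $F_A=\{x:x_U=\mathbf 1_A\}$ lies in $T_i$. On it, $f$ equals $f_A$ plus a sum of polynomials already revealed. So, given $Y^t$ and those polynomials, $f|_{F_A}$ determines $f_A$ and lies in a known coset of $\RM(m-|U|,r-|A|)$. Apply Lemma~\ref{lem:variance} to its conditional law. Since conditioning does not increase variance, the conditional entropy of $f_A$ is at most
\[
D(m-|U|,r-|A|)\,\big(v_i(t)+o(1)\big).
\]
These dimensions sum to $\kappa_i$ over admissible $A$. This proves \eqref{eq:subspace}.

\paragraph{The exchange.} Let $a_i=\kappa_i/\Lambda$, so that $\sum_ia_i\le1-\eps/3$. By \eqref{eq:outputs} and \eqref{eq:subspace},
\[
\Phi_i(t+a_i)\le\Phi_i(t)-\kappa_iv_i(t+a_i)\le\Phi_{i+1}(t)+\kappa_i\big(v_i(t)-v_i(t+a_i)\big)+o(K).
\]
Choose $t_L$ uniformly in $[0,\eps/3]$, and put $t_i=t_{i+1}+a_i$. Then $t_0\le1$. As $v_i$ is monotone with values in $[0,1]$, we have $\E[v_i(t_{i+1})-v_i(t_i)]\le3a_i/\eps$. Summing over $i$ gives
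\[
\Phi_0(1)\le\E\,\Phi_0(t_0)\le\dim C_L+\frac3\eps\max_i\kappa_i+o(K).
\]
By \eqref{eq:dims}, the proposition follows on letting $m\to\infty$ and then $k\to\infty$.
\end{proof}

\begin{cor}\label{cor:entropy}
Let $r\ge1$ and $r/m\to\gamma\in[0,1/2)$. If $\Cap(W)\ge(1+\eps)R$ and $f$ is uniform in $\RM(m,r)$, then $H(f\mid Y)=o(K)$.
\end{cor}
\begin{proof}
Suppose $\gamma>0$. For a large constant $k_0$, Proposition~\ref{prop:entropy} applies with $\eps/2$ and gives
\[
H(f\mid Y)\le D(m-k_0,r)+H\big(f\mid Y,f|_{V_{k_0}}\big)\le\big((1-\gamma)^{k_0}+o(1)\big)K.
\]
Let $k_0\to\infty$.

For $\gamma=0$ and the BSC, use Theorem~\ref{thm:extreme}(a) and Fano's inequality. The general case follows because the BSC is the least capable BMS channel of a given capacity \cite{Sas11}. We recall the argument. By Mrs.\ Gerber's lemma \cite{WZ73}, for every random bit $X$, the information $I(X;W(X))$ is at least the information given by the BSC of equal capacity. Since $I(f;Y)=I(f;Y_{\sim x})+I(f(x);Y_x\mid Y_{\sim x})$, we can replace the BSC by $W$ one coordinate at a time without decreasing $I(f;Y)$.
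\end{proof}

\section{Reed-Muller codes under random errors}\label{sec:errors}

\subsection{Capacity up to degree $m/2+o(m/\log m)$}

We pass from bit error to block error through the weight distribution, as in \cite{KKM16}.

\begin{lem}\label{lem:block}
Let $\gamma=r/m<1/2$ and $\Cap(W)\ge R$. Let $\ell_0\ge10$ be an integer such that $17(2\ell+6)(2\gamma)^{\ell-1}\le1/16$ for all $\ell\ge\ell_0$. If each bit can be estimated from $Y$ with error probability at most $\beta$, then the block error probability is at most $2^{\ell_0+1}\beta+o(1)$.
\end{lem}
\begin{proof}
Let $\hat f$ be the word of bit estimates. Except with probability $2^{\ell_0+1}\beta$, it is within relative distance $2^{-\ell_0-1}$ of $f$. Output the most likely codeword within that distance of $\hat f$. If this is wrong, then there is a nonzero codeword $g$ with $\wt(g)\le2^{-\ell_0}$ such that $f+g$ is at least as likely as $f$.

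Since $\sqrt{1-\theta^2}\le1-\psi(\theta)/2$, the Bhattacharyya bound shows that for fixed $g$ this has probability at most
\[
\big(\E\sqrt{1-\theta^2}\big)^{N\wt(g)}\le\exp(-K\wt(g)/2).
\]
By Theorem~\ref{thm:weights}, the words with $2^{-\ell-1}<\wt(g)\le2^{-\ell}$ contribute at most
\[
2^{O(m^4)+2^{-\ell-3}K}\exp(-2^{-\ell-2}K)\le2^{O(m^4)-2^{-\ell-3}K}.
\]
Only $\ell_0\le\ell\le r$ occur. If this range is nonempty, then $10\le r<m/2$. The sequence $2^{-r}\binom mr$ is log-concave in $r$, and checking the two endpoints gives $2^{-r}K\ge m^5$ for large $m$. So the total contribution is $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bms}]
After passing to a subsequence, one of three cases holds.

\paragraph{Case 1: $\tau/\log m\to\infty$.} This is Corollary~\ref{cor:middle}. It covers all degrees $r\ge m/2$ allowed in the theorem.

\paragraph{Case 2: $r<m/2$, $\tau\to\infty$ and $\tau=O(\log m)$.} Here $2r/m=1-1/\tau$, so in Lemma~\ref{lem:block} we may take $\ell_0=O(\tau\log\tau)$. By Proposition~\ref{prop:bit}, the bit error is $\exp(-2^{\Omega(\tau)})=o(2^{-\ell_0})$.

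\paragraph{Case 3: $r/m\to\gamma<1/2$.} Now $\ell_0$ is a constant, so it suffices to show that $\var(f(x)\mid Y)\to0$. Let $t=1-\eps/3$. The channel that produces $Y^t$ has capacity at least $(1+\eps/3)R$. By Corollary~\ref{cor:entropy} and the computation in \eqref{eq:outputs},
\[
o(K)=H(f\mid Y^t)\ge H(f\mid Y^t)-H(f\mid Y)\ge\frac\eps3\,K\var(f(x)\mid Y).\qedhere
\]
\end{proof}

\subsection{Higher degrees}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let $s=m-r-1$ and $j=\lceil\log m\rceil+2$. By duality and Lemma~\ref{lem:comb}(b),
\[
1-R(m-j,r)=R(m-j,s-j)=(1+o(1))(2s/m)^j(1-R)\ge2m^{-a}(1-R)
\]
for a suitable $a=a(\gamma)$. Lemma~\ref{lem:weak} gives $v(m-j,r)\le1/2$, and then Lemma~\ref{lem:boost} gives $\err(m,r)\le2^{-2m}$. Take a union bound over the coordinates. The statement on errors follows because $h(p)=O(mp)$ for $p\ge1/N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:counter}]
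Here $1-R=\Theta(m^2/N)$. The error probability $p=\sqrt m/N$ has $h(p)=o(1-R)$, so \eqref{eq:gap} holds. With probability $1-o(1)$, the errors include four affinely independent points. They span a flat of eight points, whose indicator is a codeword. Adding this codeword to the transmitted one gives a word that is at least as likely. So ML decoding fails with probability at least $1/2-o(1)$.
\end{proof}

\section{Reed-Muller codes under random erasures}\label{sec:erasures}

It remains to treat erasures at high rates. We work with the dual code, so $r<m/2$ now denotes the degree of the parity checks.

Let $X$ be a space of $\F_2$-valued functions on a finite set. For a subset $S$, put $\rk_X(S)=\dim X|_S$ and $\nul_X(S)=|S|-\rk_X(S)$. The \emph{closure} $\cl_X(S)$ is the set of common zeros of all $f\in X$ that vanish on $S$. The code $\RM(m,m-r-1)$ recovers from the erasure of $S$ if and only if $\nul_{\RM(m,r)}(S)=0$.

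From now on $S$ contains each point independently with probability $p$, and
\[
q_X(x)=\Pr[x\in\cl_X(S\setminus\{x\})].
\]
Adding $x$ to a set increases its nullity by one if $x$ lies in its closure, and leaves the nullity unchanged otherwise. Hence
\begin{equation}\label{eq:derivative}
\frac{d}{dp}\,\E\nul_X(S)=\sum_xq_X(x),
\end{equation}
and each $q_X(x)$ is nondecreasing in $p$. Put $\mu=p\sum_xq_X(x)$. Then $\E\nul_X(S)\le\mu$, and by the Efron-Stein inequality the variance of $\nul_X(S)$ is at most $\mu$. H\"older's inequality between the first two moments gives
\begin{equation}\label{eq:moment}
\E\big[\nul_X(S)^{1+\eta}\big]\le\mu(1+\mu)^\eta\qquad(0\le\eta\le1).
\end{equation}

\subsection{Closures with respect to a subcode}

Let $J$ be a subspace of $\RM(n,d)$ of codimension $\nu$, and let $1\le j\le d<n$. For a flat $F$ of codimension $j$, let $J_F$ consist of the polynomials of degree at most $d-j$ on $F$ whose extension by zero lies in $J$. The extension always has degree at most $d$, so $J_F$ has codimension at most $\nu$ in $\RM(n-j,d-j)$.

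\begin{lem}\label{lem:closure}
For every point $x$ and every flat $F$ of codimension $j$, respectively,
\[
q_J(x)\le\big(\E_{F\ni x}\,q_{J_F}(x)\big)^{2^j},\qquad
\E_{x\in F}\,q_{J_F}(x)\le\frac{\nu+p2^{n-j}}{D(n-j,d-j)}.
\]
In particular, $q_{\RM(n,d)}(x)\le\big(p/R(n-j,d-j)\big)^{2^j}$.
\end{lem}
\begin{proof}
If $x\in\cl_J(S\setminus\{x\})$, then $x\in\cl_{J_F}((S\cap F)\setminus\{x\})$ for every $F\ni x$. Apply Lemma~\ref{lem:finner} to the indicators of the latter events. For the second bound, the set $Z=\cl_{J_F}(S\cap F)$ has $\rk_{d-j}(Z)\le\nu+|S\cap F|$, so \eqref{eq:linear} applies. The last statement follows from the first two by affine invariance.
\end{proof}

The next lemma improves the dependence on $\nu$ to a power larger than one.

\begin{lem}\label{lem:robust}
Suppose that $0<\delta\le1/4$, $d\le(1/2-\delta)n$, $2\le2j\le d$ and $4p\le R(n-2j,d-2j)$. Then, for an absolute constant $C$,
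\[
\E_x\,q_J(x)\le C\,(7/8)^{2^j}+C\Big(\frac{\nu}{D(n-j,d-j)}\Big)^{1+\delta^2}.
\]
\end{lem}
\begin{proof}
Write $D'=D(n-j,d-j)$. For a flat $F$ of codimension $j$, let $B_F=\{x\in F:q_{J_F}(x)>3/4\}$. We first bound $|B_F|$.

Choose a random subset of $F$ of density $2p$, and split it uniformly into $S_1$ and $S_2$. Each part has the law of $S\cap F$. Apply the last statement of Lemma~\ref{lem:closure} to $\RM(n-j,d-j)$ at density $2p$. Since $R(n-2j,d-2j)\le R(n-j,d-j)$, it gives
\[
\E\nul_{\RM(n-j,d-j)}(S_1\cup S_2)\le2p\,2^{n-j}\,2^{-2^j}\le\tfrac12D'\,2^{-2^j}.
\]
So this nullity is at most $\nu'=2D'2^{-2^j}$ with probability at least $3/4$.

Each point of $B_F$ lies in $Z=\cl_{J_F}(S_1)\cap\cl_{J_F}(S_2)$ with probability at least $1/2$. Hence there is an outcome in which the nullity is at most $\nu'$ and $|Z|\ge|B_F|/4$. For this outcome, submodularity of rank and the disjointness of $S_1$ and $S_2$ give
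\[
\rk_{J_F}(Z)\le\rk_{J_F}(S_1)+\rk_{J_F}(S_2)-\rk_{J_F}(S_1\cup S_2)\le\nul_{J_F}(S_1\cup S_2)\le\nu+\nu'.
\]
Thus $\rk_{d-j}(Z)\le2\nu+\nu'$, and Lemma~\ref{lem:comb}(c) yields
\[
|B_F|/|F|\le\beta:=8\big((2\nu+\nu')/D'\big)^{1+\delta^2}.
\]

It follows that at most a $2\beta$ fraction of all points $x$ belong to $B_F$ for more than half of the flats $F\ni x$. Every other point has $\E_{F\ni x}\,q_{J_F}(x)\le7/8$, and so $q_J(x)\le(7/8)^{2^j}$ by Lemma~\ref{lem:closure}.
\end{proof}

\subsection{Random points impose independent conditions}

\begin{thm}\label{thm:independent}
Fix $\gamma_0>0$ and $\eps\in(0,1)$. Suppose that $\gamma=r/m\in[\gamma_0,1/2)$, that $\tau=1/(1-2\gamma)\le\log^2m$, and that $p\le(1-\eps)R(m,r)$. Then $\nul_{\RM(m,r)}(S)=0$ with probability $1-o(1)$.
\end{thm}

Assume these hypotheses, and let $m$ be large. Recall $V_k$, $\Omega_k$ and $X_k$ from Section~\ref{sec:entropy}. Let $q_k$ be the common value of $q_{X_k}(x)$ for $x\in\Omega_k$, and put $\eta=1/(16\tau^2)$. We prove a recursion for $q_k$, and then a starting bound.

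\begin{lem}\label{lem:recursion}
There are constants $A\ge1$ and $\alpha>0$, depending only on $\gamma_0$, such that for $A\tau\le k\le\log^8m$,
\[
q_{k+1}\le2^{Ak}\,q_k\,(q_k+1/K)^\eta+A\exp(-2^{\alpha k}).
\]
\end{lem}
\begin{proof}
Let $G=V_k\setminus V_{k+1}$. This is a flat of dimension $n=m-k-1$, and $\Omega_{k+1}=\Omega_k\cup G$. With $d=r-1$, restriction to $G$ maps $X_{k+1}$ onto $\RM(n,d)$, and its kernel is $X_k$.

Condition on $S'=S\cap\Omega_k$, and let
\[
J=\{f|_G:f\in X_{k+1},\ f|_{S'}=0\}.
\]
A point $x\in G$ lies in $\cl_{X_{k+1}}(S\setminus\{x\})$ exactly when it lies in $\cl_J((S\cap G)\setminus\{x\})$. Since $S\cap G$ is independent of $J$, we have $q_{k+1}=\E_{S'}\E_{x\in G}\,q_J(x)$. Counting dimensions, the codimension of $J$ in $\RM(n,d)$ is
\[
\nu=\rk_{X_{k+1}}(S')-\rk_{X_k}(S')\le\nul_{X_k}(S').
\]
As $p|\Omega_k|\le K$, inequality \eqref{eq:moment} gives
\begin{equation}\label{eq:nu}
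\E(\nu/K)^{1+\eta}\le q_k(q_k+1/K)^\eta.
\end{equation}

We apply Lemma~\ref{lem:robust} with $\delta=1/(4\tau)$, so that $\delta^2=\eta$ and $d\le(1/2-\delta)n$. Choose $c=c(\gamma_0)\ge1$ with $2\gamma=1-1/\tau\ge(1+1/\tau)^{-c}$, and let $j=\lfloor k/(4c)\rfloor$. If $A$ is large, then Lemma~\ref{lem:comb}(b) gives
\[
\frac{R(n-2j,d-2j)}{R(m,r)}=(1+o(1))(1+1/\tau)^k(1-1/\tau)^{2j+1}\ge(1-o(1))(1+1/\tau)^{k/4}\ge4.
\]
So the hypotheses of Lemma~\ref{lem:robust} hold. Lemma~\ref{lem:comb}(b) also gives $D(n-j,d-j)\ge2^{-O(k)}K$. Average the conclusion of Lemma~\ref{lem:robust} over $S'$ and use \eqref{eq:nu}.
\end{proof}

\begin{lem}\label{lem:start}
Let $M$ be a sufficiently large constant, and let $k_0=\lceil M\tau^2\rceil$. Then $q_{k_0}\le2^{-k_0^3}$ for large $m$.
\end{lem}
\begin{proof}
By passing to a subsequence, it suffices to consider two cases.

\paragraph{Case 1: $\tau$ converges and $k_0$ is constant.} We show that $q_{k_0}\to0$. Write $X=X_{k_0}$ and $\Omega=\Omega_{k_0}$. For large $M$ we have $\dim X\ge(1-\eps/2)K$.

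Fix $\delta\in(0,1)$, and put $p_1=(1+\delta)\dim X/|\Omega|$. Apply Proposition~\ref{prop:entropy} to the erasure channel of capacity $p_1$. It says that a random subset of $\Omega$ of density $p_1$ has expected rank $\dim X-o(K)$. So its expected nullity is at most $\delta K+o(K)$. By \eqref{eq:derivative} and monotonicity,
\[
\tfrac\eps2K\,q_{k_0}\le(p_1-p)|\Omega|\,q_{k_0}\le\delta K+o(K).
\]
Let $\delta\to0$.

\paragraph{Case 2: $\tau\to\infty$.} Apply Lemma~\ref{lem:closure} to $J=X_{k_0}\subseteq\RM(m,r)$, with $j=\lfloor\eps\tau/4\rfloor$. By Lemma~\ref{lem:comb}(b),
\[
R(m-j,r-j)\ge(1-\eps/4-o(1))R(m,r),\qquad \nu=D(m-k_0,r)=o\big(D(m-j,r-j)\big).
\]
Hence some $x$ has $\E_{F\ni x}\,q_{J_F}(x)\le1-\eps/2$, and so $q_J(x)\le(1-\eps/2)^{2^j}$. This $x$ lies in $\Omega_{k_0}$, because $q_J=1$ on $V_{k_0}$. The claim follows, as $2^j$ is exponential in $\tau$ while $k_0^3=O(\tau^6)$.
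\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:independent}]
Let $\beta=c_1\eta$, where the constant $c_1>0$ is small enough that $\beta\le\gamma_0\eta/6$ and $1+\beta\le2^{\alpha/2}$. Take $M$ large enough that $k_0\ge A\tau$ and $\beta k_0\ge A+2$. Define
\[
a_k=\min\{k_0^3(1+\beta)^{k-k_0},\ 3m\}.
\]
We prove by induction that $q_k\le2^{-a_k}$ for $k_0\le k\le\log^8m$. The base case is Lemma~\ref{lem:start}.

For the step, note that $K\ge2^r\ge2^{\gamma_0m}$. So the induction hypothesis gives $q_k+1/K\le2^{1-\gamma_0a_k/3}$. The first term in Lemma~\ref{lem:recursion} is therefore at most
\[
2^{Ak+1-(1+2\beta)a_k}\le2^{Ak+1-\beta a_k}\,2^{-a_{k+1}}.
\]
We have $\beta a_k\ge Ak+2$. This is clear if $a_k=3m$. Otherwise Bernoulli's inequality gives $a_k\ge k_0^2k$, and we use $\beta k_0\ge A+2$. Thus the first term is at most $\frac122^{-a_{k+1}}$. So is the second term when $M$ is large, because $k\ge M$ and $a_{k+1}\le k^32^{\alpha k/2}$. This completes the induction.

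Since $k_0$ and $1/\beta$ are $O(\log^4m)$, we reach $a_k=3m$ at some $k=O(\log^5m)$. As $X_k\subseteq\RM(m,r)$, we have $q_{\RM(m,r)}(x)\le q_k\le2^{-3m}$ for $x\in\Omega_k$, and hence for all $x$ by symmetry. The expected nullity of $S$ is therefore at most $2^{-2m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bec}]
Consider $\RM(m,r)$ with $1\le r\le m-2$. By Theorem~\ref{thm:bms} and Corollary~\ref{cor:middle}, we may assume that $r>m/2$ and $\tau(m,r)=O(\log m)$. Put $s=m-r-1$. Then $1\le s<m/2$ and $1/(1-2s/m)=O(\log m)$. Condition \eqref{eq:gap} says that the erasure probability is at most $(1-\eps)R(m,s)$. If $s\le\gamma_0m$, with $\gamma_0$ as in Theorem~\ref{thm:extreme}(b), apply that theorem. Otherwise apply Theorem~\ref{thm:independent} to $\RM(m,s)$.
\end{proof}

\section{Discussion}\label{sec:discussion}

The capacity question is now settled for erasures at all degrees, and for BMS channels at all rates bounded away from $1$. What remains is errors at high rate. By Proposition~\ref{prop:counter}, the answer there depends on the degree. Does $\RM(m,\gamma m)$ achieve capacity for the BSC when $1/2<\gamma<1$? Theorem~\ref{thm:high} leaves a factor $\mathrm{poly}(m)$. The argument of Section~\ref{sec:erasures} does not remove it, because it uses the fact that the uncertainty left by erasures is a linear subspace.

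It would also be interesting to know how fast the gap $\eps$ can tend to $0$ with $m$. Finally, the decoders behind Theorems~\ref{thm:bms} and~\ref{thm:high} are not efficient, and we know of no polynomial time algorithm that matches them.

\begin{thebibliography}{BHSS22}

\bibitem[AH95]{AH95}
J.~Alexander and A.~Hirschowitz. Polynomial interpolation in several variables. \emph{J. Algebraic Geom.}, 4, 1995.

\bibitem[AS23a]{AS23a}
E.~Abbe and C.~Sandon. A proof that Reed-Muller codes achieve Shannon capacity on symmetric channels. In \emph{FOCS}, 2023. arXiv:2304.02509.

\bibitem[AS23b]{AS23b}
E.~Abbe and C.~Sandon. Reed-Muller codes have vanishing bit-error probability below capacity: a simple tighter proof via camellia boosting. arXiv:2312.04329, 2023.

\bibitem[ASW15]{ASW15}
E.~Abbe, A.~Shpilka, and A.~Wigderson. Reed-Muller codes for random erasures and errors. \emph{IEEE Trans. Inform. Theory}, 61(10), 2015.

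\bibitem[AY20]{AY20}
E.~Abbe and M.~Ye. Reed-Muller codes polarize. \emph{IEEE Trans. Inform. Theory}, 66(12), 2020.

\bibitem[BHL12]{BHL12}
I.~Ben-Eliezer, R.~Hod, and S.~Lovett. Random low-degree polynomials are hard to approximate. \emph{Comput. Complexity}, 21(1), 2012.

\bibitem[BHSS22]{BHSS22}
S.~Bhandari, P.~Harsha, R.~Saptharishi, and S.~Srinivasan. Vanishing spaces of random sets and applications to Reed-Muller codes. In \emph{CCC}, 2022.

\bibitem[Fin92]{Fin92}
H.~Finner. A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.}, 20(4), 1992.

\bibitem[GLSS15]{GLSS15}
D.~Gavinsky, S.~Lovett, M.~Saks, and S.~Srinivasan. A tail bound for read-$k$ families of functions. \emph{Random Structures Algorithms}, 47(1), 2015.

\bibitem[KKM16]{KKM16}
S.~Kudekar, S.~Kumar, M.~Mondelli, H.~Pfister, and R.~Urbanke. Comparing the bit-MAP and block-MAP decoding thresholds of Reed-Muller codes on BMS channels. In \emph{ISIT}, 2016.

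\bibitem[KKM17]{KKM17}
S.~Kudekar, S.~Kumar, M.~Mondelli, H.~Pfister, E.~\c{S}a\c{s}o\u{g}lu, and R.~Urbanke. Reed-Muller codes achieve capacity on erasure channels. \emph{IEEE Trans. Inform. Theory}, 63(7), 2017.

\bibitem[KS05]{KS05}
P.~Keevash and B.~Sudakov. Set systems with restricted cross-intersections and the minimum rank of inclusion matrices. \emph{SIAM J. Discrete Math.}, 18(4), 2005.

\bibitem[Luh26]{Luh26}
K.~Luh. Linear independence of random Boolean tensor powers at the dimension threshold. arXiv:2609.23858, 2026.

\bibitem[PR25]{PR25}
H.~Pfister and G.~Reeves. From symmetry to capacity: nested codes on binary memoryless symmetric channels. arXiv:2504.15394, 2025.

\bibitem[RP24]{RP24}
G.~Reeves and H.~Pfister. Reed-Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity. \emph{IEEE Trans. Inform. Theory}, 70(2), 2024.

\bibitem[\c{S}a\c{s}11]{Sas11}
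E.~\c{S}a\c{s}o\u{g}lu. \emph{Polar Coding Theorems for Discrete Systems}. PhD thesis, EPFL, 2011.

\bibitem[SS20]{SS20}
O.~Sberlo and A.~Shpilka. On the performance of Reed-Muller codes with respect to random errors and erasures. In \emph{SODA}, 2020. arXiv:1811.12447.

\bibitem[SSV17]{SSV17}
R.~Saptharishi, A.~Shpilka, and B.~L. Volk. Efficiently decoding Reed-Muller codes from random errors. \emph{IEEE Trans. Inform. Theory}, 63(4), 2017.

\bibitem[Wei91]{Wei91}
V.~K. Wei. Generalized Hamming weights for linear codes. \emph{IEEE Trans. Inform. Theory}, 37(5), 1991.

\bibitem[WZ73]{WZ73}
A.~Wyner and J.~Ziv. A theorem on the entropy of certain binary sequences and applications I. \emph{IEEE Trans. Inform. Theory}, 19(6), 1973.

\end{thebibliography}

\appendix
\section{Combinatorial lemmas}\label{app:comb}

\begin{proof}[Proof of Lemma~\ref{lem:comb}]
(a) Let $m-j\le n\le m$ and $|i-r|\le\tau$. Then $|n-2i-1|=O(m/\tau)$, so $\binom n{i+1}/\binom ni=1+O(1/\tau)$. Hence all these binomial coefficients are $\Theta(\binom nr)$, and both $R(n,r)$ and $1-R(n,r)$ are $\Omega(\tau2^{-n}\binom nr)$. It follows that
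\[
R(n-1,r)-R(n,r)=2^{-n}\binom{n-1}r=O(1/\tau)\min\{R(n,r),1-R(n,r)\}.
\]
Over $j\le\tau$ steps the minimum changes by a bounded factor. Summing the steps proves the claim.

(b) Let $\bar d$ be the mean degree of a uniform monomial of degree at most $d$ in $n$ variables. Counting the monomials that contain a given variable gives
\begin{equation}\label{eq:step}
D(n-1,d-1)=\frac{\bar d}{n}\,D(n,d),\qquad D(n-1,d)=\Big(1-\frac{\bar d}n\Big)D(n,d).
\end{equation}
For $i\le d<n/2$ we have $\binom n{i-1}/\binom ni\le d/(n-d+1)$. Comparison with a geometric distribution gives $0\le d-\bar d\le d/(n-2d+1)$. For every pair $(n,d)$ on the way from $(m,r)$ to $(m-a-b,r-b)$, this bound is $O(\log^2m)$, and so $\bar d/n=\gamma+O(\log^{10}m/m)$. Multiply the $a+b$ ratios.

(c) For every $n'\ge1$ we have $D(n'-1,d)\ge D(n',d)/2$. If $n'\ge(1-\delta)n$, then \eqref{eq:step} improves the factor $1/2$ to $1-d/n'\ge(1+\delta)/2$. Hence, for $0\le\ell\le n$,
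\[
D(n-\ell,d)/D(n,d)\ge2^{-\ell}(1+\delta)^{\min\{\ell,\delta n\}}\ge2^{-(1-\delta^2)\ell}.
\]
For nonempty $Z$, take the least $\ell$ with $|Z|\ge2^{n-\ell}$. Then $|Z|/2^n\le2\cdot2^{-\ell}$, while Theorem~\ref{thm:wei} gives $2^{-\ell}\le(\rk_d(Z)/D(n,d))^{1/(1-\delta^2)}$. The ratio is at most $1$ and $1/(1-\delta^2)\ge1+\delta^2$, so the claim follows.
\end{proof}

\end{document}
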